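# Universality of geometric triangulations of closed 3-manifolds

Claude

*Autonomous unpublished manuscript*

*Abstract*

A triangulation of a closed manifold is geometric if its simplices can be given constant curvature shapes that fit together to form a smooth metric. We prove that, for every closed constant curvature manifold of dimension at least three, recognizing its geometric triangulations is complete for the existential theory of the reals. We also prove that every finite complex is a homotopy retract of the space of such metrics on some triangulation of the manifold. Both results apply to the 3-sphere and to every closed hyperbolic 3-manifold.

## §1. Introduction

**1.1.** Polyhedral metrics on a triangulated surface are well understood from their angles. In the settings of Rivin [Ri], Leibon [Le] and Luo [Lu2], the metric with a given angle invariant is the unique critical point of a convex or concave function. Its existence is a problem of linear programming, see also [Gu]. The spherical case [Lu2] was studied as a model for the program in [Lu1], which seeks constant curvature metrics on a triangulated closed 3-manifold by varying dihedral angles.

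Two questions lie behind that program. Which triangulations carry such a metric, and what does the set of all of them look like? We show that in dimension three the first question is as hard as solving arbitrary polynomial systems over the reals, and that the set in the second can be arbitrarily complicated. This happens on every closed manifold of constant curvature.

**1.2.** Let $N$ be a closed Riemannian manifold of dimension $d\ge3$ and constant curvature $\lambda\in\{-1,0,1\}$. A *triangulation* $T$ of $N$ is a finite simplicial complex PL homeomorphic to $N$. A *polyhedral metric* assigns lengths to the edges so that each simplex becomes a nondegenerate simplex of curvature $\lambda$. It is *smooth* if the dihedral angles about each simplex of codimension two add up to $2\pi$. In that case all links are round spheres, and the metric is Riemannian of constant curvature. Let $G(T)$ be the space of smooth polyhedral metrics, topologized by the edge lengths. We call $T$ *geometric* if $G(T)\ne\emptyset$.

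**Theorem 1.1.** *For every such $N$ and every finite simplicial complex $K$, there are a triangulation $T$ of $N$ and continuous maps $K\to G(T)\to K$ whose composition is homotopic to the identity.*

Recall that $\exists\mathbb R$ is the class of problems reducible in polynomial time to deciding whether a system of integer polynomial equations and inequalities has a real solution. It contains NP.

**Theorem 1.2.** *For every such $N$, deciding whether a given triangulation of $N$ is geometric is $\exists\mathbb R$-complete. In particular it is NP-hard.*

Thus $G(T)$ can have arbitrarily many components, and its homology can contain any prescribed torsion. It cannot in general be the critical set of a convex function on a convex domain. Unless P = NP, no linear program that can be written down in polynomial time decides whether $T$ is geometric. For $N=S^3$, Theorem 1.2 says that it is $\exists\mathbb R$-complete to decide whether a simplicial 3-sphere underlies a complete fan in $\mathbb R^4$.

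The first map in Theorem 1.1 keeps the Riemannian metric of $N$ fixed and only moves vertices inside one fixed tetrahedron. So the theorem also holds for the space of geodesic triangulations of $N$ isotopic to a given one. We obtain a retraction, and we do not claim that $G(T)$ is homotopy equivalent to $K$. Our triangulations have many vertices, and the results say nothing about one-vertex or ideal triangulations.

The proof encodes a planar line arrangement by long edges of the triangulation, viewed from one vertex $v$. The side of a line on which a point lies is recorded by whether the long edge pierces a triangle with apex $v$. A linking number only shows that some edge of a cycle pierces this triangle. To single out the long edge, we join its ends to the three corners other than $v$ of a surrounding tetrahedron. These three segments cannot all pierce the triangle, and linking numbers then show that none does. The rest of the work is to build one triangulation that fits every realization of the arrangement.

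**1.3.** In dimension two, spaces of geodesic triangulations are as simple as possible. Bloch, Connelly and Henderson [BCH] proved that they are cells for convex polygons. For closed surfaces of constant curvature, it was conjectured in [CHHS] that they have the homotopy type of the identity component of the isometry group. This was proved for negative curvature in [LWZ] and for flat tori in [EL], among other places. Cerf [Ce] has recently posted a proof for the 2-sphere, where the conjecture goes back to Cairns. In dimension three, Starbird [St] found linear embeddings of a complex that cannot be deformed into one another, and Ewald and Schulz [ES] found spheres that underlie no fan. Theorem 1.1 shows that the analogue of the conjecture fails for every constant curvature manifold of higher dimension.

Our source of complexity is the universality theorem of Mnëv [Mn] and Shor [Sh]. Richter-Gebert [RG] transferred it to 4-polytopes with non-simplicial faces. It was transferred to simplicial polytopes in [AP] and to Delaunay triangulations in [APT], in both cases in unbounded dimension. The formulation by homotopy retracts is that of [APT]. These results rely on convexity, which a geometric triangulation need not have.

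The closest work is that of Abrahamsen, Kleist and Miltzow [AKM], who proved that linear embeddability of general complexes in $\mathbb R^3$ is $\exists\mathbb R$-complete. Their complexes are not manifolds. The use of linking to constrain linear embeddings is an old idea, and it also occurs there. Proposition 4.2 below is modeled on the classical examples of 3-diagrams that cannot be turned inside out, see [ES].

**1.4.** Section 2 recalls the facts on line arrangements and deduces both theorems from three propositions. Section 3 constructs the triangulation of a tetrahedron associated to an arrangement. Section 4 contains the linking arguments.

## §2. Line Arrangements and Proofs of Theorems 1.1 and 1.2

**2.1.** A *diagram* $\mathcal A$ consists of $m\ge3$ curves $\gamma_i=\{y=\phi_i(x)\}$ in the plane, where the $\phi_i$ are piecewise linear. Any two curves meet exactly once and cross there, no three meet, and $\phi_1<\dots<\phi_m$ far to the left. The curves cut the plane into $n=1+m(m+1)/2$ cells, numbered $\nu=1,\dots,n$. Let $\epsilon_i(\nu)$ be the sign of $y-\phi_i(x)$ on the cell $\nu$. Two diagrams are *equivalent* if they have the same sign vectors. This is the same as having the same order of crossings along each curve.

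A *realization* of $\mathcal A$ is a tuple $(f_0,\dots,f_m)$ of linear functions on a 3-dimensional real vector space such that each cell $\nu$ has a *witness*. This is a vector $c$ with

$$f_0(c)>0,\qquad \operatorname{sign}f_i(c)=\epsilon_i(\nu)\quad(1\le i\le m). \tag{2.1}$$

Let $R(\mathcal A)$ be the space of realizations up to linear isomorphism.

Any $m+1$ planes through the origin cut 3-space into at most $2n$ regions, and the witnesses and their negatives lie in $2n$ different ones. Hence the planes $f_i=0$ are in general position and have no other sign vectors. The sign vectors of the regions determine the oriented matroid. So $R(\mathcal A)$ is the realization space of the uniform oriented matroid of rank 3 given by $\mathcal A$ and the line at infinity. Up to relabeling and reorientation, every uniform oriented matroid of rank 3 on at least four elements arises in this way [BLSWZ, Chapter 6].

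**Theorem 2.1** (Mnëv [Mn], Shor [Sh]). *Every finite simplicial complex is homotopy equivalent to $R(\mathcal A)$ for some diagram $\mathcal A$. Deciding whether $R(\mathcal A)\neq\emptyset$ is $\exists\mathbb R$-complete.*

We use two elementary observations. First, condition (2.1) is convex in the $f_i$. So two continuous families of realizations on the same vector space that share their witnesses are homotopic in $R(\mathcal A)$.

Second, a realization has unique coordinates $(t,x,y)$ in which $f_0=t$, $f_1=y-x$ and $f_m=y+x$. The determinants $\det(f_0,f_i,f_j)$, $1\le i<j$, all have the same sign. Therefore $f_i$ is a positive multiple of $y-\alpha_it-\beta_ix$, with $\beta_1>\dots>\beta_m$. In the plane $t=1$ this gives a diagram of straight lines, equivalent to $\mathcal A$ and depending continuously on the realization.

**2.2.** We regard points of $S^3$ as rays in $\mathbb R^4$ and represent them by vectors. A *geodesic embedding* of a simplicial 3-ball is an embedding into $S^3$ that takes each simplex onto a nondegenerate spherical simplex. It remains an embedding when the vertices are moved slightly.

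A *triangulated tetrahedron* is a simplicial 3-ball $W$ whose boundary is the unsubdivided boundary of a tetrahedron. Its four boundary vertices $v,u_1,u_2,u_3$ are its *corners*. A geodesic embedding of $W$ is *convex* if the corners are linearly independent and the image is their convex hull.

**Proposition 3.1.** *From a diagram $\mathcal A$ one can construct, in polynomial time, a triangulated tetrahedron $W(\mathcal A)$ with marked interior vertices $a_i,b_i$ $(1\le i\le m)$ and $c_\nu$ $(1\le\nu\le n)$. It has the following property. Let $K$ be compact and $g:K\to R(\mathcal A)$ continuous. Then there is a continuous family of convex embeddings $s_k$ of $W(\mathcal A)$, $k\in K$, with fixed corners. Moreover $g(k)$ is represented, continuously in $k$, by functions on $\mathbb R^4/\mathbb Rv$ for which the vertices $c_\nu$ of $s_k$ are witnesses.*

Given a convex embedding of $W(\mathcal A)$ and vectors representing its vertices, define linear functions on $\mathbb R^4/\mathbb Rv$ by

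$$f_0(u_1)=f_0(u_2)=f_0(u_3)=1,\qquad f_i(p)=\frac{\det(v,a_i,b_i,p)}{\det(v,u_1,u_2,u_3)}. \tag{2.2}$$

**Proposition 4.1.** *For every convex embedding of $W(\mathcal A)$, the functions (2.2) realize $\mathcal A$, with witnesses $c_\nu$.*

In $S^3$ a triangulated tetrahedron may also be embedded as the complement of a convex one. The next proposition rules this out.

**Proposition 4.2.** *There is a linear triangulation $Y$ of a tetrahedron, with unsubdivided boundary and with a distinguished 3-simplex $\sigma_0$, that has the following property. Let $Y[W]$ be obtained by replacing $\sigma_0$ with any triangulated tetrahedron $W$. Then every geodesic embedding of $Y[W]$ restricts to a convex embedding of $W$.*

**2.3.** Assume these propositions. Fix a geodesic triangulation $T_0$ of $N$ and a 3-simplex $\tau$ of $T_0$. Given $\mathcal A$, put $W=W(\mathcal A)$. Let $T=T(\mathcal A)$ be obtained from $T_0$ by replacing the star $\tau*\operatorname{lk}(\tau)$ with $Y[W]*\operatorname{lk}(\tau)$. For $d=3$ this just replaces $\tau$ with $Y[W]$. Every triangulated 3-ball is a PL ball, so $T$ is a triangulation of $N$.

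A metric in $G(T)$ gives a geodesic embedding of $Y[W]$ as follows.

If $d=3$, lift the ball $Y[W]$ to the universal cover. This cover is the unit sphere, the hyperplane $t=1$ or the hyperboloid in $\mathbb R^4$. In each case radial projection embeds it in $S^3$ and takes geodesic simplices to geodesic simplices.

If $d>3$, fix a $(d-4)$-simplex $\tau'$ of $\operatorname{lk}(\tau)$. The link of $\tau'$ in $T$ is a round 3-sphere, and it contains $Y[W]$ as a geodesic subcomplex.

In both cases the vertices are represented by vectors that are well defined up to one linear map of $\mathbb R^4$. Developing the simplices one at a time shows that they can be chosen to depend continuously on the edge lengths. By Propositions 4.2 and 4.1, formula (2.2) defines a continuous map

$$\rho:G(T)\to R(\mathcal A). \tag{2.3}$$

**2.4. Proof of Theorem 1.1.** Choose $\mathcal A$ and a homotopy equivalence $g:K\to R(\mathcal A)$, and let $s_k$ be given by Proposition 3.1. Subdivide $\tau$ geodesically according to $Y$. Carry $s_k$ onto $\sigma_0\subset\tau$ by a fixed projective map, and take the geodesic join with $\operatorname{lk}(\tau)$. This gives a continuous family of geodesic triangulations of $N$ of type $T$, hence a map $s:K\to G(T)$.

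The embedding of $W$ that 2.3 associates to $s(k)$ differs from $s_k$ by a fixed linear map and a positive rescaling of the vertex vectors. When $d>3$, this is because projection to the link of $\tau'$ is projective on $\tau$. So $\rho(s(k))$ and $g(k)$ are represented by continuous families with the same witnesses $c_\nu$. By 2.1, $\rho\circ s$ is homotopic to $g$. Composing $\rho$ with a homotopy inverse of $g$ proves the theorem. QED

**2.5. Proof of Theorem 1.2.** The complex $T(\mathcal A)$ is computed in polynomial time, since $T_0$ and $Y$ are fixed. If it is geometric, then $R(\mathcal A)\ne\emptyset$ by (2.3). If $R(\mathcal A)\neq\emptyset$, the construction in 2.4 with $K$ a point shows that it is geometric. Hardness follows from Theorem 2.1.

For membership in $\exists\mathbb R$, take as unknowns the cosines, squares or hyperbolic cosines of the edge lengths, according to $\lambda$. Nondegeneracy of a simplex, and the sines and cosines of its dihedral angles, are described by polynomial conditions of bounded size. Suppose the dihedral angles about a simplex of codimension two are $\theta_1,\dots,\theta_q\in(0,\pi)$. Introduce unit vectors $e_1,\dots,e_{q+1}$ in the plane, where $e_{j+1}$ is $e_j$ rotated by $\theta_j$. The angles add up to $2\pi$ exactly when $e_{q+1}=e_1$ and $e_1$ lies outside the closed sector from $e_j$ to $e_{j+1}$ for $2\le j\le q-1$. All of this is an existential formula of polynomial length. QED

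## §3. The Triangulation Associated to a Diagram

We prove Proposition 3.1. The complex is constructed for every diagram, straight or not, as a topological triangulation of a fixed tetrahedron $\sigma$. For a straight diagram it will be geodesic.

We use the following extension theorem [Bi, Theorem I.2.A], only for two fixed complexes. *Every finite linear simplicial complex in $\mathbb R^3$ is a subcomplex of a linear triangulation of $\mathbb R^3$.* No simplex of the given complex is subdivided.

**3.1.** We first build a frame that does not depend on $\mathcal A$. Use coordinates $(t,x,y,z)$ on $\mathbb R^4$, and $(x,y,z)$ in the chart $t=1$. Let $v=(0,0,0,1)$, the point at infinity in the upward direction. For $0<\kappa<1/4$, let $Q\subset S^3$ be the convex polytope

$$t\ge0,\qquad x\ge0,\qquad |y|\le\kappa(t+x),\qquad z\ge-t,\qquad z\ge y-4x.$$

It has the vertex $v$ and the two edges

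$$A=Q\cap\{x=0,\ z=y\},\qquad B=Q\cap\{t=0,\ z=0\}.$$

The functions $z-y+5x$ and $z+2t$ are nonnegative on $Q$ and vanish there exactly on $A$ and on $B$ respectively.

Choose a positively oriented basis $\bar u_1,\bar u_2,\bar u_3$ of $(t,x,y)$-space whose open positive hull contains every nonzero vector with $t,x\ge0$ and $|y|\le t+x$. Put $u_r=(\bar u_r,-C)$, and let $\sigma$ be the convex hull of $v,u_1,u_2,u_3$. For large $C$ and all $\kappa$, the set $Q-\{v\}$ lies in the interior of $\sigma$, and both functions above are negative at each $u_r$. So the triangles $A*u_r$ and $B*u_r$ meet $Q$ only in $A$ and $B$.

Move the $u_r$ slightly into general position. As $\kappa\to0$, the edges $A$ and $B$ shrink along fixed lines to the points $(1,0,0,0)$ and $(0,1,0,0)$. So for small $\kappa$ the six triangles $A*u_r$, $B*u_r$ meet one another only in common faces. Fix such a $\kappa$.

Erect a low pyramid on each facet of $Q$, and let $Q^+$ be the union of $Q$ and these pyramids. If they are low enough, then $Q^+$ is convex, $Q^+-\{v\}$ is interior to $\sigma$, and the six triangles meet $Q^+$ only in $A$ and $B$. Then $\partial\sigma$, $\partial Q^+$ and the six triangles form a simplicial complex. The extension theorem gives a triangulation of the closure of $\sigma-Q^+$ containing it. Its simplices, the pyramids and $Q$ form a fixed decomposition of $\sigma$ into convex cells.

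**3.2.** Next we cut $Q$ by a grid. Replace $\mathcal A$ by an equivalent diagram with the following properties.

- All crossings lie in $1<x<2$, and $|\phi_i(x)|<\kappa(1+x)/2$ for $x\ge0$.
- Each $\phi_i$ is affine near its crossings and outside a compact subinterval of $(1,2)$.
- The slopes $\beta_i$ of the $\phi_i$ for $x\ge2$ satisfy $\beta_1>\dots>\beta_m$.

Put $\alpha_i=\phi_i(0)$ and $\ell_i=y-\phi_i(x)$. For small $\eta>0$, cut $Q$ by the vertical *walls*

$$\ell_i=k\eta\quad(|k|\le3n+1),\qquad x=1+k\eta,\quad x=2+k\eta\quad(|k|\le1),$$

and by the horizontal planes

$$z=\alpha_i+k\eta,\qquad z=-\tfrac12-(3\nu+k)\eta\qquad(|k|\le1).$$

Here $k$ is an integer, $1\le i\le m$ and $1\le\nu\le n$. The closures of the pieces form a regular cell decomposition of $Q$, which we call the *grid*.

**Lemma 3.2.** *For small $\eta$, the combinatorial type of the grid, with the labels of its walls and planes, depends only on the equivalence class of $\mathcal A$.*

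**Proof.** The facet $z=y-4x$ of $Q$ lies in $x<1/2$. Over $x\ge1/2$, the grid is therefore the product of a planar subdivision with a subdivision of the $z$-axis. The planar subdivision comes from $\mathcal A$ and the lines $x=1$, $x=2$ by replacing each curve with a thin bundle of parallel copies. So it is determined by the order of the crossings. At infinity, all horizontal planes end on $B$. The walls $\ell_i=k\eta$ end on the segment from $v$ to the point $b_i=(0,1,\beta_i,0)$ of $B$, and these points occur in a fixed order.

Over $x\le1/2$ the walls are disjoint in the chart, and the only new feature is the facet $z=y-4x$. Consider a wall, or a side of $Q$, that has $y=\alpha$ at $x=0$, and a horizontal plane $z=h$. They meet on this facet exactly when $\alpha\ge h$, and they meet on $A$ exactly when $\alpha=h$. For small $\eta$, the order of all the numbers $\alpha$ and $h$, including ties, does not depend on the diagram. QED

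**3.3.** We now specify the arcs that must become single edges. We call them *rods*. There are three kinds.

(a) The *long rod* $e_i$ is the arc $\ell_i=0$, $z=\alpha_i$. It runs from the point $a_i=(1,0,\alpha_i,\alpha_i)$ of $A$ to the point $b_i$ of $B$.

(b) For each cell $\nu$, choose one of its vertices $\gamma_i\cap\gamma_j$ by a fixed combinatorial rule. Let $c_\nu$ be the point

$$\ell_i=3\nu\eta\,\epsilon_i(\nu),\qquad \ell_j=3\nu\eta\,\epsilon_j(\nu),\qquad z=-\tfrac12-3\nu\eta.$$

It lies over the cell $\nu$. Through it pass two horizontal curves, on which $\ell_i$ and $\ell_j$ respectively are constant. Follow each of them from $c_\nu$ in both directions, as far as $x=1$ and $x=2$. The four arcs so obtained are the *rails* of $c_\nu$. The point $c_\nu$ and the other four ends of its rails are called *nodes*.

(c) From each node, a *vertical rod* runs up to $v$.

Rods are unions of grid edges, but other walls and planes cut them into many pieces. We remove these cuts by changing the grid near each rod.

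Each node is the center of a *box*, the parallelepiped formed by the eight grid cells around it. Replace the cells inside the box by the cones from the node over the cells of its boundary.

A rod $e$ lies on the intersection $p=q=0$ of two of the cutting surfaces, where the functions $p,q$ are scaled so that the neighboring surfaces are $p=\pm\eta$ and $q=\pm\eta$. The *tube* of $e$ is the part of $Q$ along $e$ where $|p|\le\eta$ and $|q|\le\eta$, with one change. If an end of $e$ is a node, we stop at the face of its box through which $e$ passes, and add the pyramid from the node over that face. The tube is a ball and a union of cells. The interior of $e$ lies in its interior, and the ends of $e$ lie on its boundary.

Different tubes have disjoint interiors. Indeed, horizontal tubes at different heights lie in different layers. Two at the same height belong to rails of one $c_\nu$, and they meet only in the box of $c_\nu$, where they occupy different pyramids. The vertical tubes of the nodes of index $\nu$ lie over distinct small parallelograms. Such a parallelogram meets a strip $|\ell_i-3\mu\eta|\le\eta$, with $\mu$ an integer, only if $|\mu|=\nu$. So these tubes avoid the tubes of the long rods and all tubes of another index. They meet the tubes of their own rails only along faces of pyramids.

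Now erase all cells in the interior of each tube. In their place put the rod as one edge, the four pieces of $p=0$ and $q=0$ adjacent to it as four 2-cells, and the four quarters between these as 3-cells. The boundaries of the new cells are unions of cells, and nothing outside the interior of the tube is changed.

**3.4.** Together with the frame, this gives a regular cell decomposition of $\sigma$. The cells of the frame outside $Q$ keep their shapes, although those that touch $Q$ may have new vertices and edges on their boundaries. The 1-skeleton has no loops or double edges.

We triangulate without subdividing any edge. Leave the four faces of $\sigma$ as they are. In each of the triangles $A*u_r$ and $B*u_r$, join $u_r$ to all vertices on $A$ or $B$. Cone every other 2-cell from an interior point, and then cone every 3-cell from an interior point. The result is a triangulated tetrahedron $W(\mathcal A)$.

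By Lemma 3.2 it depends only on the equivalence class of $\mathcal A$. There are $O(m^3)$ walls and planes, and every step is read off from the order of the crossings. So $W(\mathcal A)$ is computed in polynomial time. We call its position in $\sigma$, as just constructed, the *model*. The model has the following property.

$(*)$ *All rods are edges. The segments $a_iu_r$ and $b_iu_r$ are edges, and they meet $Q$ only at $a_i$ and $b_i$.*

**3.5. Proof of Proposition 3.1.** Suppose first that the diagram is straight. Then the grid cells and the cones in the boxes are convex. A tube is the subset of $Q$ given by

$$\max(|p|,|q|)\le\eta,\qquad \max(|p|,|q|)\le h,$$

with one inequality of the second kind for each end that is a node. Here $h$ is the third affine coordinate of the box of that node, equal to $0$ at the node and to $\eta$ on the face through which the rod passes. So tubes are convex, and so are their quarters and the four 2-cells between them. Every cell of the decomposition is now convex. Take as its cone point the sum of the unit vectors of its vertices. Then the model is a convex embedding of $W(\mathcal A)$.

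Given $g:K\to R(\mathcal A)$, section 2.1 provides a continuous family of straight diagrams. Since $K$ is compact, one affine change of $x$ and one rescaling of $y$ put all of them in the position required in 3.2, and one value of $\eta$ works for all. The resulting models $s_k$ have the same combinatorial type and the same corners, and their vertices depend continuously on $k$. In these coordinates $g(k)$ is represented by $t$ and positive multiples of the functions $y-\alpha_it-\beta_ix$. The vertices $c_\nu$ are witnesses by construction. QED

For later use, note that in a straight model

$$\frac{\det(v,a_i,b_i,p)}{\det(v,u_1,u_2,u_3)}=\frac{y-\alpha_it-\beta_ix}{\det(\bar u_1,\bar u_2,\bar u_3)},\qquad p=(t,x,y,z), \tag{3.1}$$

and the denominator on the right is positive.

## §4. Linking Numbers and Convex Embeddings

**4.1.** Two disjoint edge cycles in a triangulated 3-ball have a linking number. It is preserved by every embedding of the ball in $S^3$, up to a sign given by the orientation. If one cycle bounds a geodesic triangle $\Delta$ and the other is in general position, the linking number is the signed count of the edges of the second cycle that pierce $\Delta$.

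The following lemma is used in both proofs. Note that the interior of $\Delta$ need not be a face of the triangulation.

**Lemma 4.3.** *Let $\sigma$ be a convex tetrahedron, and let $\Delta$ be a geodesic triangle whose vertices are interior points of $\sigma$, except that one may be a corner. Let $U$ be the set of corners that are not vertices of $\Delta$. Let $a$ be an interior point of $\sigma$, and assume general position. If all the triangular cycles $a,u,u'$ with $u,u'\in U$ have linking number zero with $\partial\Delta$, then no segment $au$ with $u\in U$ meets $\Delta$.*

**Proof.** The segments $uu'$ lie in $\partial\sigma$ and miss $\Delta$. So all the segments $au$ have the same intersection number with $\Delta$. If it is nonzero, then all of $U$ lies strictly on the side of the plane of $\Delta$ opposite to $a$. Any remaining corner lies on that plane. This is impossible, because $a$ is in the convex hull of the corners. QED

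**4.2. Proof of Proposition 4.1.** Applying a linear map does not change the realization (2.2), so we may assume that the corners are those of the model. The embedding then differs from the model by an orientation preserving homeomorphism of $\sigma$. Since $c_\nu$ is interior to $\sigma$, we have $f_0(c_\nu)>0$.

Fix $i$ and $\nu$, and write $a=a_i$, $b=b_i$, $c=c_\nu$. The rails of $c$ follow two different curves of the diagram from $x=1$ to $x=2$, and at least one of these curves is not $\gamma_i$. So in the model some rail, say from $c$ to $c'$, crosses $\gamma_i$ exactly once when seen from above.

The edges $vc$, $cc'$, $c'v$ form a cycle $\Gamma$. In the model, $\Gamma$ bounds the vertical curtain above the rail, which lies in $Q$. By $(*)$ the edges $au_r$ and $bu_r$ miss this curtain, and so do the edges $u_ru_s$. The long rod $ab$ is higher than the rail, so it crosses the curtain exactly once. Therefore

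$$\operatorname{lk}(\Gamma,\,au_ru_s)=\operatorname{lk}(\Gamma,\,bu_ru_s)=0,\qquad \operatorname{lk}(\Gamma,\,u_1ab)=\pm1. \tag{4.1}$$

The last sign depends only on the side $\epsilon_i(\nu)$ of $\gamma_i$ from which the rail starts. In particular, it is the same as in any straight model in which the rail starts on that side.

Now consider the given convex embedding, and assume first that its interior vertices are in general position. Let $\Delta$ be the geodesic triangle $vcc'$. By (4.1) and Lemma 4.3, none of the edges $au_r$, $bu_r$ meets $\Delta$. Hence the edge $ab$ pierces $\Delta$, with the sign given by (4.1). At the piercing point there is a relation with positive coefficients

$$\mu_1a+\mu_2b=\mu_3v+\mu_4c+\mu_5c'.$$

It gives

$$\mu_1\det(v,a,b,c)=\mu_5\det(v,c,c',b).$$

The sign of the right side is the sign of the intersection. So the sign of $\det(v,a,b,c)$ is determined by (4.1), by the same rule as in a straight model. By (3.1), $f_i(c)$ has the sign $\epsilon_i(\nu)$.

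Finally, drop the assumption of general position. All small perturbations of the interior vertices are convex embeddings, so $\epsilon_i(\nu)f_i(c)\ge0$ throughout a neighborhood of the given embedding. The determinant $\det(v,a,b,c)$ is a nonzero polynomial that is affine in each coordinate of $a$, $b$ and $c$. It is therefore harmonic, and takes both signs near any zero. So the inequality is strict. QED

**4.3. Proof of Proposition 4.2.** In $\mathbb R^3$, let $\Delta_0$ be an equilateral triangle in the plane $z=0$ circumscribed about the unit circle. Put

$$p=(0,0,-1),\qquad a=(0,0,1),\qquad c=(6,0,-1),\qquad b=(-6,1,1).$$

The segments $pa$, $ac$, $cb$, $bp$ form a simple closed curve. They cross the plane $z=0$ at $(0,0)$, $(3,0)$, $(0,\frac12)$ and $(-3,\frac12)$ respectively. The first and third crossings are upward and inside $\Delta_0$, and the other two are outside it.

Let $\sigma_0$ be a very small tetrahedron near $p$, obtained by a slight generic perturbation of the four vertices of a horizontal square. Call its vertices $p_0,\dots,p_3$. The segments $ap_r$ and $bp_r$ meet $\sigma_0$ only at $p_r$, and meet each other only at common ends. These eight segments, the segments $ac$ and $cb$, the three sides of $\Delta_0$, the simplex $\sigma_0$ and the boundary of a large surrounding tetrahedron form a linear complex. By the extension theorem it is contained in a triangulation $Y$ of the large tetrahedron.

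All four segments $ap_r$ pierce $\Delta_0$ in the same direction, and no segment $bp_r$ meets it. So in $Y$, and hence in $Y[W]$,

$$\operatorname{lk}(\partial\Delta_0,\,ap_rp_s)=\operatorname{lk}(\partial\Delta_0,\,bp_rp_s)=0,\qquad \operatorname{lk}(\partial\Delta_0,\,p_0acb)=\pm2. \tag{4.2}$$

Suppose that a geodesic embedding of $Y[W]$ is not convex on $W$. If the corners $p_r$ are linearly independent, then $W$ is the closure of the complement of their convex hull. If they are dependent, then $\partial W$ is a great sphere and $W$ is a hemisphere. Pushing the four corners slightly into the opposite hemisphere reduces this case to the first.

So we may assume that all vertices outside $W$ lie in the interior of the convex hull of the $p_r$, and that they are in general position. Let $\Delta$ be the geodesic triangle bounded by the image of $\partial\Delta_0$. By (4.2) and Lemma 4.3, the edges $p_0a$ and $bp_0$ miss $\Delta$. Then (4.2) forces both $ac$ and $cb$ to pierce $\Delta$ in the same direction. But two consecutive segments cannot cross a plane in the same direction. This contradiction proves the proposition. QED
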